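# Smooth wavelet Riesz bases and the arithmetic of the dilation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(a,L)$ for which $L^2(\mathbb R)$ has a wavelet Riesz basis with dilation $a>1$, integer translations and $L$ well-localized generators. Such a basis exists if and only if $a$ is algebraic and its minimal polynomial, evaluated at $1$, divides $L$. In particular, a single Schwartz function can generate such a basis exactly when $1/(a-1)$ is an algebraic integer. The obstruction extends to every expansive dilation of $\mathbb R^n$. We also prove that the Hardy space $H^2(\mathbb R)$ has no Riesz wavelet in the Schwartz class, which answers a question of Seip from 1993.

## 1. Introduction

Let $A$ be a real $n\times n$ matrix that is expansive, meaning that all its eigenvalues have modulus greater than $1$. Put $B=A^T$ and $b=|\det A|$. A family $\psi_1,\dots,\psi_L$ is a *Riesz wavelet* if the functions
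$$\psi_{l,j,k}(x)=b^{j/2}\psi_l(A^jx-k),\qquad 1\le l\le L,\ j\in\mathbb Z,\ k\in\mathbb Z^n,$$
form a Riesz basis of $L^2(\mathbb R^n)$. Equivalently, the synthesis operator $Tc=\sum c_{l,j,k}\psi_{l,j,k}$ is an isomorphism from $\ell^2$ onto $L^2$.

We use $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Call $\psi$ *localized* if $\hat\psi$ is continuous and
$$\|\psi\|_*=\sum_{m\in\mathbb Z}(1+2^m)^{n/2}\sup_{2^m\le|\xi|<2^{m+1}}|\hat\psi(\xi)|<\infty .$$
This is a mild condition. It holds if $\hat\psi$ is continuous and $|\hat\psi(\xi)|\le C\min(|\xi|^\varepsilon,|\xi|^{-n/2-\varepsilon})$, so the Haar function is localized. Schwartz generators of a Riesz wavelet are always localized (Section 2).

### Previous results

Georgiadis, Johnsen and Nielsen [GJN, Theorem 3.7 and Remark 3.10] studied when the smooth systems of the Frazier–Jawerth $\varphi$-transform are bases. They expected that one generator would not suffice for $n>1$. The underlying problem is to decide which dilations, and how many generators, allow a well-localized wavelet basis. The following is known.

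* Daubechies [D] asked whether well-localized *orthonormal* wavelets exist for irrational dilations. They do not, by Chui–Shi [CS] and Bownik [B2]. For $a=p/q$ in lowest terms, Auscher [A1] constructed them with $p-q$ generators.
* In $\mathbb R^n$, Bownik constructed orthonormal wavelets of any finite regularity with $b-1$ generators for integer matrices [B1], and Schwartz orthonormal wavelets for rational matrices [B3]. For integer $A$, a well-localized orthonormal wavelet must have $(b-1)\mid L$; see [BR, §3].
* Auscher [A2] proved that $H^2(\mathbb R)=\{f\in L^2:\hat f=0\text{ on }(-\infty,0)\}$ has no well-localized orthonormal or biorthogonal wavelet. Seip [S] asked whether it has a Riesz wavelet in the Schwartz class. This is Problem 2.2 in the list of Bownik and Rzeszotnik [BR].

These obstructions use orthogonality, or a dual basis that is again a wavelet system. A general Riesz wavelet has neither. Already for $a=2$, its negative scales need not span a shift-invariant space [LTW], so the usual dimension function is unavailable.

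### New results

For algebraic $a$, let $m_a\in\mathbb Z[x]$ be its minimal polynomial, normalized to have coprime coefficients.

**Theorem 1.** *Let $a>1$ and $L\ge1$. For Riesz wavelets in $L^2(\mathbb R)$ with dilation $a$ and $L$ generators, the following are equivalent.*

1. *There is one with localized generators.*
2. *There is one with all $\hat\psi_l\in C_c^\infty(\mathbb R\setminus\{0\})$.*
3. *There is one with all $\psi_l\in C_c^\infty(\mathbb R)$.*
4. *The number $a$ is algebraic and $m_a(1)$ divides $L$.*

The leading coefficient of the minimal polynomial of $1/(a-1)$ is $\pm m_a(1)$. So one generator suffices exactly when $1/(a-1)$ is an algebraic integer, as for $\sqrt2$ and the golden ratio. For $\sqrt3$ the possible $L$ are the even numbers. For $\pi$ there are none. Thus the Riesz basis version of Daubechies's question has a positive answer, precisely for the algebraic irrationals.

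Let $\Lambda=\sum_{j\in\mathbb Z}B^j\mathbb Z^n$. Let $\Delta_A\subset\mathbb R$ be the additive group generated by the numbers $\det(\lambda_1,\dots,\lambda_n)$ with $\lambda_i\in\Lambda$.

**Theorem 2.** *If $L^2(\mathbb R^n)$ has a Riesz wavelet with dilation $A$ and $L$ localized generators, then*
$$\frac{L}{|\det A|-1}\in\Delta_A .$$

For integer $A$ we have $\Delta_A\subset\mathbb Z[1/b]$, so $(b-1)\mid L$. By [B1], the least possible $L$ is therefore exactly $b-1$. Dyadic bases need a multiple of $2^n-1$ generators, which confirms the expectation in [GJN] with no assumption on the dual basis.

Moreover, almost every expansive matrix admits no localized Riesz wavelet. Indeed, $A$ must satisfy one of countably many equations $L=(\pm\det A-1)Q(A)$, where $Q$ is an integer polynomial in the entries of $A$ and $1/\det A$. None of these is an identity, since it fails where $\pm\det A=1$.

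**Theorem 3.** *For no $a>1$ and no finite $L$ do localized functions $\psi_1,\dots,\psi_L\in H^2(\mathbb R)$ generate a wavelet Riesz basis of $H^2(\mathbb R)$. In particular, Seip's question has a negative answer.*

Generators are complex-valued throughout. We do not claim a converse to Theorem 2 for $n>1$.

**Sources of the methods.** Proposition 5 is a form of the gap-labelling theorem for almost periodic operators [JM, C, BLT]. We include an elementary proof. The proof of Theorem 3 is in the spirit of index obstructions to localized Wannier bases [LT]. Section 5 is related to Meyer's smoothing of the Shannon wavelet and to the interpolation of wavelet sets of Dai and Larson [DL].

## 2. Reduction to band-limited generators

**Lemma 4.** *The synthesis operator of a single function $\psi$ has norm at most $C_A\|\psi\|_*$. Consequently, if a localized Riesz wavelet exists for $L^2(\mathbb R^n)$ or $H^2(\mathbb R)$, then one exists for the same space, $A$ and $L$ with all $\hat\psi_l\in C_c^\infty(\mathbb R^n\setminus\{0\})$.*

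*Proof.* Suppose $|\hat\varphi|\le M\mathbf 1_E$, where $E=\{2^m\le|\xi|<2^{m+1}\}$. Periodization and Cauchy–Schwarz give
$$\sum_k|\langle f,\varphi_{j,k}\rangle|^2=b^j\int_{[0,1]^n}\Big|\sum_k\hat f(B^j(\xi+k))\overline{\hat\varphi(\xi+k)}\Big|^2d\xi\le C(1+2^m)^nM^2\int_{B^jE}|\hat f|^2 .$$
The sets $B^jE$ have overlap bounded independently of $m$, because $\|B^{-j}\|<1/2$ for large $j$. Summing over $j$, and then applying the triangle inequality over the shells, proves the bound.

Cutting off and mollifying $\hat\psi$ approximates any localized $\psi$ in $\|\cdot\|_*$, and this can be done within $H^2$. A small perturbation of an isomorphism is an isomorphism. ∎

Suppose $\psi$ is a Schwartz generator of a Riesz wavelet and $\hat f$ has compact support. The identity above shows that $\sum_k|\langle f,\psi_{j,k}\rangle|^2\to|\hat\psi(0)|^2\|f\|^2$ as $j\to\infty$. These sums are summable in $j$. Hence $\hat\psi(0)=0$, and $\psi$ is localized.

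## 3. Proof of Theorem 3

Suppose $T:\ell^2\to H^2$ is an isomorphism. By Lemma 4 we may assume that the generators are Schwartz functions.

Let $u(x)=(x-i)/(x+i)$. Multiplication by $u$ is an isometry $M_u$ of $H^2$. Its range consists of the functions whose holomorphic extension vanishes at $i$. So $M_u$ is Fredholm of index $-1$.

Let $D$ be the diagonal unitary on $\ell^2$ with entries $d_{l,j,k}=u(a^{-j}k)$ for $j\ge0$ and $d_{l,j,k}=1$ for $j<0$. We claim that $M_uT-TD$ is Hilbert–Schmidt.

For $j<0$, the bound $\sum_k|\psi_{l,j,k}(x)|^2\le Ca^j$ gives
$$\sum_k\|(u-1)\psi_{l,j,k}\|_2^2\le Ca^j\|u-1\|_2^2 .$$
For $j\ge0$ put $h=a^{-j}$. The intervals between $hk$ and $h(k+y)$, $k\in\mathbb Z$, overlap at most $|y|+1$ times. By Cauchy–Schwarz,
$$\sum_k\|(u-u(hk))\psi_{l,j,k}\|_2^2=\int\sum_k|u(h(k+y))-u(hk)|^2|\psi_l(y)|^2dy\le h\|u'\|_2^2\int|y|(|y|+1)|\psi_l(y)|^2dy .$$
Since $u-1$ and $u'$ lie in $L^2$, both bounds are summable over their ranges of $j$. This proves the claim.

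Thus $T^{-1}M_uT$ is a compact perturbation of a unitary and has index $0$. This is a contradiction. ∎

## 4. Proof of Theorem 2

The number $L/(b-1)=L\sum_{j<0}b^j$ is the spatial density of the basis elements at negative scales. We realize it as the trace of a projection and show that such traces lie in $\Delta_A$. All operators in this section act on the frequency side.

### 4.1. A trace

Let $U_\lambda f(\xi)=f(\xi-\lambda)$. The finite sums $X=\sum_{\lambda\in\Lambda}m_\lambda U_\lambda$ with $m_\lambda\in L^\infty(\mathbb R^n)$ form a $*$-algebra. Let $\mathcal N$ be its operator norm closure. Testing $X$ on functions supported in small balls shows that
$$\|m_\lambda\|_\infty\le\|X\|.\tag{1}$$
So the coefficient $m_0$ is defined for every $X\in\mathcal N$.

Let $\mathcal N_c$ be the union of the $C^*$-algebras $\mathbf 1_K\mathcal N\mathbf 1_K$ over compact sets $K$. On it define $\tau(X)=\int m_0$. This functional is bounded on each $\mathbf 1_K\mathcal N\mathbf 1_K$. It is a trace, because for finite sums
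$$\tau(XX')=\sum_\lambda\int m_\lambda(\xi)m'_{-\lambda}(\xi-\lambda)\,d\xi=\tau(X'X).$$
If $Y\in\mathcal N_c$ has closed range, the partial isometry in its polar decomposition lies in $\mathcal N_c$. Therefore
$$\text{the projections onto }\operatorname{ran}Y\text{ and }(\ker Y)^\perp\text{ have the same trace.}\tag{2}$$

Call a finite sum *smooth* if all its coefficients lie in $C_c^\infty(\mathbb R^n)$.

**Proposition 5.** *Let $\Pi\in\mathcal N_c$ be an orthogonal projection that is a norm limit of self-adjoint smooth sums. Then $\tau(\Pi)\in\Delta_A$.*

*Proof. Step 1: a nearby projection.* Choose a self-adjoint smooth $q$ with $\|q-\Pi\|<1/10$. Then $r=q-q^2$ has norm less than $1/8$. By the binomial series for $(1-4r)^{-1/2}$, the spectral projection of $q$ for $(1/2,\infty)$ is
$$e=q+\sum_{k\ge1}\binom{2k}{k}\Big(q-\frac12\Big)r^k.\tag{3}$$
Since $\|e-\Pi\|<1$, applying (2) to $e\Pi$ gives $\tau(e)=\tau(\Pi)$.

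*Step 2: deforming the translations.* The translations occurring in $q$, together with $\mathbb Z^n$, generate a free abelian subgroup of $\Lambda$. Write it as $\omega_0\mathbb Z^d$, where the $n\times d$ matrix $\omega_0$ is injective on $\mathbb Z^d$.

For any real $n\times d$ matrix $\omega$, make $\ell^1(\mathbb Z^d;C_b(\mathbb R^n))$ a Banach algebra with the product
$$(xy)_\gamma(\xi)=\sum_\alpha x_\alpha(\xi)\,y_{\gamma-\alpha}(\xi-\omega\alpha).$$
For $\omega=\omega_0$ this is the operator product. Regard the coefficients of $q$ as a fixed element of this space, and let $r_\omega=q-q^2$ in the product given by $\omega$.

The element $r_{\omega_0}^k$ has $O(k^d)$ nonzero coefficients, each bounded by $8^{-k}$ by (1). So $\|r_{\omega_0}^{k_0}\|_1<7^{-k_0}$ for some $k_0$. By continuity, the same holds for all $\omega$ in a ball $\mathcal O$ around $\omega_0$.

Write $r_\omega^k$ as a product of factors $r_\omega^{k_0}$ and fewer than $k_0$ factors $r_\omega$. In the expanded product, each factor is evaluated at a point $\xi-\omega\beta$ with $|\beta|\le Ck$. A derivative of order $m$ in $\omega$ affects at most $m$ factors. Hence
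$$\|\partial_\omega^m r_\omega^k\|_1\le C_mk^{2m}7^{-k}\qquad(\omega\in\mathcal O,\ m\ge0).$$
It follows that (3) defines an idempotent $e_\omega$ that depends smoothly on $\omega\in\mathcal O$. Every term of (3) has $q$ as its leftmost factor, so all coefficients of $e_\omega$ are supported in one fixed compact set. Thus
$$t(\omega)=\int(e_\omega)_0(\xi)\,d\xi$$
is smooth on $\mathcal O$, and $t(\omega_0)=\tau(\Pi)$.

*Step 3: integrality.* We claim that
$$\omega\in\mathcal O,\quad \omega\mathbb Z^d\subset g\mathbb Z^n,\quad g\in GL_n(\mathbb R)\quad\Longrightarrow\quad t(\omega)\in(\det g)\,\mathbb Z.\tag{4}$$
For $\xi\in\mathbb R^n$ and $\theta\in\mathbb R^d$, represent the algebra on $\ell^2(\xi+g\mathbb Z^n)$ by
$$(xF)(\zeta)=\sum_\gamma e^{2\pi i\theta\cdot\gamma}x_\gamma(\zeta)F(\zeta-\omega\gamma).$$
The image of $e_\omega$ is an idempotent with finitely many nonzero rows. Its rank equals its trace,
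$$\sum_{k\in\mathbb Z^n}\ \sum_{\gamma:\,\omega\gamma=0}e^{2\pi i\theta\cdot\gamma}(e_\omega)_\gamma(\xi+gk).$$
This is a continuous integer-valued function of $(\xi,\theta)$, hence constant. Integrating over $\theta\in[0,1]^d$ and $\xi\in g[0,1]^n$ proves (4).

*Step 4: the form of $t$.* By (4), $t$ takes values in $N^{-n}\mathbb Z$ on the grid $\mathcal O\cap N^{-1}\mathbb Z^{n\times d}$. Its differences of order $n+1$ on this grid are $O(N^{-n-1})$ locally uniformly, so they vanish for large $N$. Therefore all derivatives of order $n+1$ vanish, and $t$ is a polynomial.

Let $\omega$ be a grid point. For $h$ near the $n\times n$ identity, (4) shows that the continuous function $t(h\omega)/\det h$ takes values in $N^{-n}\mathbb Z$. Thus $t(h\omega)=\det h\cdot t(\omega)$. By density of the grid points, this is a polynomial identity in $h$ and $\omega$. So $t$ is multilinear and alternating in the rows of $\omega$:
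$$t(\omega)=\sum_{I=\{i_1<\dots<i_n\}}c_I\det\omega_I ,$$
where $\omega_I$ consists of the columns indexed by $I$. The mixed grid difference in the entries $(1,i_1),\dots,(n,i_n)$ equals $c_IN^{-n}$. Hence $c_I\in\mathbb Z$, and $t(\omega_0)\in\Delta_A$. ∎

### 4.2. The projection onto the negative scales

By Lemma 4, assume the $\hat\psi_l$ are smooth and supported in a compact set $K_0$ with $0\notin K_0$. Let $c\le1\le C$ be Riesz bounds. The frame operator at scale $j$ is
$$S_jf=\sum_{l,k}\langle f,\hat\psi_{l,j,k}\rangle\hat\psi_{l,j,k}=\sum_{l,k}\hat\psi_l(B^{-j}\cdot)\,\overline{\hat\psi_l(B^{-j}\cdot-k)}\;U_{B^jk}f ,$$
which is a smooth finite sum. The strong sum $S=\sum_jS_j$ satisfies $c\le S\le C$.

Let $V$ be the closed span of the $\hat\psi_{l,j,k}$ with $j<0$, and let $\Pi$ be the orthogonal projection onto $V$. All functions in $V$ are supported in one compact set.

*Low frequencies almost lie in $V$.* We show that
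$$\|(1-\Pi)\mathbf 1_{\{|\xi|<\delta\}}\|\to0\qquad(\delta\to0).\tag{5}$$
If $\delta$ is small, $B^jK_0$ meets $\{|\xi|<\delta\}$ only for very negative $j$, and those sets $B^jK_0$ are close to $0$. So $S$ maps functions supported in this ball to elements of $V$ supported in a ball whose radius tends to $0$ with $\delta$.

Choose a polynomial $p$ with $p(0)=0$ and $\|p(S)-1\|<\varepsilon$. Iterating the last observation, $p(S)f\in V$ whenever $f$ is supported in a sufficiently small ball. This proves (5).

*Approximation by smooth sums.* Choose $\chi_N\in C_c^\infty$ with $0\le\chi_N\le1$, equal to $1$ on $\bigcup_{j<-N}B^jK_0$, and with supports shrinking to $\{0\}$. Put
$$H_N=\chi_N+\sum_{-N\le j<0}S_j .$$
For $j<-N$ we have $\langle S_jf,f\rangle=\langle S_j\chi_N^{1/2}f,\chi_N^{1/2}f\rangle$. Hence $\sum_{j<-N}\langle S_jf,f\rangle\le C\langle\chi_Nf,f\rangle$. The negative scales form a Riesz basis of $V$, so
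$$\langle H_Nf,f\rangle\ge C^{-1}\sum_{j<0}\langle S_jf,f\rangle\ge(c/C)\|f\|^2\qquad(f\in V).$$
Thus $\Pi H_N\Pi$ vanishes on $V^\perp$ and has spectrum in $[c/C,C+1]$ on $V$. By (5),
$$H_N-\Pi H_N\Pi=\chi_N-\Pi\chi_N\Pi\to0\quad\text{in norm.}$$
Take a real polynomial $p$ with $p(0)=0$ and $|p-1|<\varepsilon$ on $[c/C,C+1]$. Then $\|p(H_N)-\Pi\|<2\varepsilon$ for large $N$. So $\Pi\in\mathcal N_c$, and Proposition 5 gives $\tau(\Pi)\in\Delta_A$.

*The value of the trace.* Let $\Pi'$ project onto the closed span $V'$ of the scales $j\le0$. It is the conjugate of $\Pi$ by the unitary dilation, and this conjugation sends $mU_\lambda$ to $m(B^{-1}\cdot)U_{B\lambda}$. Hence $\tau(\Pi')=b\,\tau(\Pi)$.

Let $\Omega$ be the union of $L$ disjoint unit lattice cubes $\Omega_l$, and put
$$R=\sum_{l,k}\hat\psi_l\,U_k\mathbf 1_{\Omega_l}\in\mathcal N_c .$$
This operator sends the orthonormal basis $\mathbf 1_{\Omega_l}e^{-2\pi ik\cdot\xi}$ of $L^2(\Omega)$ to the functions $\hat\psi_{l,0,k}$, and it vanishes on $L^2(\Omega)^\perp$. By the Riesz property, $(1-\Pi)R$ maps $L^2(\Omega)$ isomorphically onto $V'\ominus V$. Now (2) gives
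$$(b-1)\tau(\Pi)=\tau(\Pi'-\Pi)=\tau(\mathbf 1_\Omega)=L .$$
This proves Theorem 2. ∎

## 5. Smoothing a generic wavelet set

From now on $n=1$. For a step function $f$ with compact support, write
$$\operatorname{Per}f(\xi)=\sum_{k\in\mathbb Z}f(\xi+k),\qquad \operatorname{Dil}f(\xi)=\sum_{j\in\mathbb Z}f(a^j\xi).$$
The second sum is used only when $0\notin\operatorname{supp}f$.

A *generic wavelet set of order $L$* is a finite union $W$ of bounded intervals, bounded away from $0$ and with no endpoint in the field $\mathbb Q(a)$, such that
$$\operatorname{Per}\mathbf 1_W=L,\qquad\operatorname{Dil}\mathbf 1_W=1\qquad\text{a.e.}$$

**Proposition 6.** *If a generic wavelet set of order $L$ exists, then there is a Riesz wavelet with $L$ generators and all $\hat\psi_l\in C_c^\infty(\mathbb R\setminus\{0\})$.*

*Proof. Two matchings.* Write $W$ as a union of intervals $[\alpha,\beta)$. By right continuity, the first identity then holds everywhere and the second holds off $0$. Let $W_l^+$ consist of the $l$-th smallest point of $W$ in each coset of $\mathbb Z$. It is a finite union of maximal intervals $[\alpha,\beta)$ with endpoints outside $\mathbb Q(a)$. Let $W_l^-$ be the union of the corresponding intervals $(\alpha,\beta]$, and let $\partial_l$ be the set of their endpoints.

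Let $Y$ be the disjoint union of circles $\mathbb R/a^j\mathbb Z$, one for each $(l,j)$, with Lebesgue measure. Fourier series identify $\ell^2$ with $L^2(Y)$, and synthesis becomes
$$\widehat{TC}(\xi)=\sum_{l,j}\hat\psi_l(a^{-j}\xi)\,C(l,j,\xi\bmod a^j).\tag{6}$$
The tiling identities give two measure-preserving bijections $\pi_\pm:\mathbb R\setminus\{0\}\to Y$, defined by
$$\pi_\pm(\xi)=(l,j,\xi\bmod a^j)\quad\text{when }a^{-j}\xi\in W_l^\pm .$$
They differ exactly on $Z=\bigcup_{l,j}a^j\partial_l$. So $\kappa=\pi_-^{-1}\pi_+$ permutes $Z$. It satisfies $\kappa(a\xi)=a\kappa(\xi)$ and $\kappa(\xi)-\xi\in\Lambda=\mathbb Z[a,a^{-1}]$.

*Use of genericity.* The group of maps $\xi\mapsto a^j\xi+\lambda$, with $j\in\mathbb Z$ and $\lambda\in\Lambda$, acts freely on $\mathbb R\setminus\mathbb Q(a)$. This has two consequences.

First, $\kappa^N=\mathrm{id}$ for some $N\geq1$. Indeed, $Z$ is finite modulo dilations, so there is $N$ with $\kappa^N\xi\in a^{\mathbb Z}\xi$ for all $\xi\in Z$. Also $\kappa^N\xi\in\xi+\Lambda$. Freeness forces $\kappa^N\xi=\xi$.

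Second, there is $\rho:Z\to(0,\infty)$ with $\rho(a\xi)=a\rho(\xi)$ and $\rho(\kappa\xi)=\rho(\xi)$. To define it, choose a base point $\xi_0$ in each orbit and put $\rho(a^j\xi_0+\lambda)=a^j$.

*The generators.* For $\xi\in Z$ and $|t|\le1$ write $\xi_t=\xi+\eta\rho(\xi)t$. Take $\eta>0$ so small that the intervals $I_\xi=\{\xi_t:|t|\le1\}$ are disjoint and avoid $0$. This is possible because $Z$ is finite modulo dilations.

Choose a smooth $r:[-1,1]\to[0,1]$ equal to $0$ near $-1$ and to $1$ near $1$. Put
$$h_+=r\,e^{i(1-r)},\qquad h_-=1-r .$$
Set $\hat\psi_l(\xi_t)=h_+(t)$ if $\xi$ is a left endpoint of $W_l^+$, and $\hat\psi_l(\xi_t)=h_-(t)$ if $\xi$ is a right endpoint. Elsewhere set $\hat\psi_l=\mathbf 1_{W_l^+}$. Then $\hat\psi_l\in C_c^\infty(\mathbb R\setminus\{0\})$.

*Invertibility.* Define $\pi=\pi_+$ off $\bigcup I_\xi$, and $\pi(\xi_t)=\pi_-(\xi)+\eta\rho(\xi)t$. For $t<0$ we have $\pi(\xi_t)=\pi_+(\xi_t)$. For $t\ge0$ we have $\pi((\kappa\xi)_t)=\pi_+(\xi_t)$. So $\pi$ is also a measure-preserving bijection onto $Y$.

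Put $F=C\circ\pi$. By (6), $\widehat{TC}=F$ off $\bigcup I_\xi$. On $I_\xi$, only the indices $(l,j)$ of $\pi_-(\xi)$ and $\pi_+(\xi)$ contribute, and
$$\widehat{TC}(\xi_t)=h_-(t)F(\xi_t)+h_+(t)F((\kappa\xi)_t).$$
The substitution $\xi_t\mapsto(\kappa\xi)_t$ induces a unitary $\mathcal K$ that commutes with $h_\pm$ and satisfies $\mathcal K^N=1$. Therefore
$$(h_-+h_+\mathcal K)^{-1}=\frac{\sum_{m=0}^{N-1}h_-^{N-1-m}(-h_+\mathcal K)^m}{h_-^N-(-h_+)^N},\tag{7}$$
provided the denominator has no zero on $[-1,1]$. A zero would require $r=1/2$ and $(-e^{i/2})^N=1$. But $e^{i/2}$ is not a root of unity. So (7) is bounded, and $T$ is an isomorphism. ∎

**Example.** Let $a=(1+\sqrt5)/2$, $x=\sqrt2-1$ and $y=x/a+2/a^4$. Put
$$W=[a(x-1),\,x-1]\ \cup\ [x,\,y]\ \cup\ [y+1,\,a^3x]\ \cup\ [a^3x+2,\,ax+5-a].$$
Translated by $1,0,-1,-3$ respectively, the four intervals tile $[ax-a+1,ax-a+2]$. The dilates of the first interval tile the negative half-line. The other three, multiplied by $a^4,a^2,1$ respectively, tile $[a^4x,a^5x]$, because $a^2+2a^{-2}=5-a$. So $W$ is a generic wavelet set of order $1$. Proposition 6 turns it into a Schwartz Riesz wavelet whose dilation is the golden ratio.

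## 6. Construction of generic wavelet sets

**Proposition 7.** *If $a>1$ is algebraic and $m_a(1)\mid L$, then a generic wavelet set of order $L$ exists.*

Suppose first that $a=p/q$ in lowest terms. Then $\ell=L/(a-1)$ and $a\ell$ are integers. Take $J=[-c,\ell-c]$ with $c\in(0,\ell)$ irrational. The set $W=aJ\setminus J$ has the required properties.

For the rest of this section $a$ is irrational. We will place a few short intervals so that the gaps they leave in the translation tiling and in the dilation tiling have the same weighted length. Two lemmas then let us fill both families of gaps at once with finitely many intervals.

### 6.1. Moving an interval almost anywhere modulo 1

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$. If $\|qa^m\|\to0$ as $m\to\infty$ for some positive integer $q$, fix such an integer $q_0$. Otherwise put $q_0=1$. Let $K$ be any positive multiple of $q_0$.

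Let $V$ be a compact interval with $0\notin V$, and let $0<\varepsilon<1$. An *$\varepsilon$-chain from $V$* is a sequence
$$\sigma_0=0,\qquad\sigma_i=\sigma_{i-1}+k_ia^{j_i}\qquad(k_i,j_i\in\mathbb Z,\ 1\le i\le r)$$
whose *auxiliary intervals* $a^{-j_i}(V+\sigma_i)$, $1\le i\le r$, are pairwise disjoint subsets of $(K-\varepsilon,K+\varepsilon)\setminus\{K\}$. Its *shift* is $\sigma_r$. Note that no $V+\sigma_i$ contains $0$.

Given a chain and a subinterval $J\subset V$, put
$$g_J=\mathbf 1_{J+\sigma_r}+\sum_{i=1}^r\Big(\mathbf 1_{a^{-j_i}(J+\sigma_{i-1})}-\mathbf 1_{a^{-j_i}(J+\sigma_i)}\Big).$$
The two intervals in each bracket differ by an integer translation, and the dilation sums telescope. Hence
$$\operatorname{Per}g_J=\operatorname{Per}\mathbf 1_{J+\sigma_r},\qquad\operatorname{Dil}g_J=\operatorname{Dil}\mathbf 1_J.\tag{8}$$
The negative terms of $g_J$ are supported in the auxiliary intervals.

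**Lemma 8.** *For all $V$ and $\varepsilon$, the shifts of $\varepsilon$-chains from $V$ are dense modulo $1$.*

*Proof.* Let $\Theta$ be the set of $\theta\in\mathbb R/\mathbb Z$ such that, for every $V$ and $\varepsilon$, some $\varepsilon$-chain from $V$ has shift within $\varepsilon$ of $\theta$. This set is closed. It suffices to show that it is the whole circle.

A chain from $V$ with shift $\sigma$ can be followed by any $\varepsilon'$-chain from $V+\sigma$, provided $\varepsilon'$ is less than the distance from $K$ to the earlier auxiliary intervals. So $\Theta$ is closed under addition.

For large $j$, the single step $\sigma_1=Ka^j$ is an $\varepsilon$-chain, with auxiliary interval $K+a^{-j}V$. So $\Theta$ contains every limit point of $Ka^j$ modulo $1$. A nonempty closed subsemigroup of the circle is a subgroup. Thus $\Theta$ is finite or is the whole circle.

Suppose $\Theta$ has finite order $q$. Then $\|qKa^m\|\to0$. By the choice of $K$, it follows that $\|Ka^m\|\to0$. Write $Ka^m=N_m+\delta_m$ with $N_m\in\mathbb Z$ and $\delta_m\to0$. Since $a$ is irrational, no two consecutive $\delta_m$ vanish.

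Fix $0<\eta<1/(2a)$. When $\delta_m\ne0$, choose $j=j(m)$ with $\eta\le a^j|\delta_m|<a\eta$. Then $j(m)\to\infty$. Along a subsequence, $a^j\delta_m\to\theta$ with $\eta\le|\theta|\le a\eta$. Consider
$$\sigma_1=Ka^{j+m},\qquad\sigma_2=\sigma_1+(K-N_m)a^j=Ka^j+a^j\delta_m .$$
The auxiliary intervals are
$$K+a^{-j-m}V\qquad\text{and}\qquad K+a^{-j}(V+a^j\delta_m).$$
If $\operatorname{dist}(V,0)\ge1$, then for large $m$ they are disjoint, avoid $K$, and lie within $\varepsilon$ of $K$. Also $\sigma_2\to\theta$ modulo $1$. A general $V$ is first moved far from $0$ by a single step, whose shift can be taken arbitrarily close to $0$ modulo $1$.

Hence $\theta\in\Theta$. Since $\eta$ is arbitrarily small, $\Theta$ is infinite, a contradiction. ∎

### 6.2. From approximate to exact matching

Let $\mathcal U$ and $\mathcal V$ be finite labelled families of nondegenerate compact intervals with the same total length. The intervals may overlap. Call the right endpoints in $\mathcal U$ and the left endpoints in $\mathcal V$ *positive*, and the other endpoints *negative*.

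Suppose the positive endpoints are paired bijectively with the negative ones. A *perturbation* moves the two endpoints of each pair by a common amount, which may depend on the pair. It preserves the equality of total lengths.

**Lemma 9.** *Suppose a dense set $\Sigma(U,V)\subset\mathbb R$ is given for each $U\in\mathcal U$ and $V\in\mathcal V$. After an arbitrarily small perturbation, the intervals can be cut into finitely many subintervals, and the pieces of $\mathcal V$ matched bijectively with those of $\mathcal U$, so that a piece $J$ of $V$ matched into $U$ corresponds to $J+\sigma$ for some $\sigma\in\Sigma(U,V)$.*

*Proof.* We use induction on the number of intervals. The empty case is trivial.

*Case 1: there are $U=[u,u']$ and $V=[v,v']$ whose left endpoints are not paired with each other.* Let $u^*,v^*$ be the partners of $u,v$. Move the pair $\{v,v^*\}$ slightly so that $\sigma=u-v\in\Sigma(U,V)$. By symmetry assume $|V|\le|U|$.

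Match $V$ with $V+\sigma\subset U$. Form a smaller system by deleting $V$ and replacing $U$ by $U'=[v'+\sigma,u']$. In the pairing, the new endpoint $v'+\sigma$ takes the place of $v'$, and $u^*$ is paired with $v^*$. Positive endpoints are still paired with negative ones.

Any small perturbation of the smaller system lifts to the original one: move $u$ and $v$ by the common amount by which $u^*$ and $v^*$ move. This preserves the decomposition $U=(V+\sigma)\cup U'$.

If $U'$ is a single point, delete it too. If its two endpoints were paired with each other, keep them fixed. Otherwise pair their partners, and in the lift move both endpoints with those partners. In all cases the induction hypothesis finishes the proof.

*Case 2: there is no such pair.* Then each family consists of one interval, $U=[u,u']$ and $V=[v,v']$. They have equal lengths, and $u$ is paired with $v$. Choose $\sigma\in\Sigma(U,V)$ with $u<v+\sigma<u'$, and match $[v,u'-\sigma]$ with $[v+\sigma,u']$. The remaining piece $[u'-\sigma,v']$ is carried onto $[u,v+\sigma]$ by the translation $u-u'+\sigma$. A small move of the pair $\{u,v\}$ puts this number in $\Sigma(U,V)$. ∎

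### 6.3. The initial intervals

This is the only place where the arithmetic hypothesis is used. Let $p(x)=\sum_{s=0}^dn_sx^s$ be the integer multiple of $m_a$ with $p(1)=-L$. Then
$$\sum_{s=1}^dn_s(a^s-1)=p(a)-p(1)=L.\tag{9}$$
Choose numbers
$$0<c<c'<z_1<z_1'<\dots<z_d<z_d'<\tfrac12,\qquad c'<ac .$$
We define $E=2d+4$ points $y_e=x_e+k_e$, with $k_e\in\mathbb Z$. Each has a left weight $u_e$ and a right weight $v_e$, both powers of $a$. In the table, $1\le s\le d$. The power $R$ of $a$ and the integers $K,K_s$ are chosen below.

| $e$ | $x_e$ | $k_e$ | $u_e$ | $v_e$ |
|---|---|---|---|---|
| $1$ | $-c$ | $0$ | $1$ | $a$ |
| $2$ | $0$ | $K$ | $a$ | $a$ |
| $3$ | $c$ | $0$ | $a$ | $R$ |
| $4$ | $c'$ | $0$ | $R$ | $1$ |
| $2s+3$ | $z_s$ | $K_s$ | $1$ | $a^s$ |
| $2s+4$ | $z_s'$ | $K_s+n_s$ | $a^s$ | $1$ |

We have $x_1<\dots<x_E<x_1+L$. Also $v_e=u_{e+1}$ for $e<E$, and $v_E=u_1=1$. By (9),
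$$\sum_e(u_e-v_e)k_e=L.\tag{10}$$

**Claim.** *One can choose $R$, the $K_s$, and a positive multiple $K$ of $q_0$ so that the following holds. There is a family $\mathcal V^0$ of $E$ nondegenerate compact intervals avoiding $0$, whose left endpoints are the numbers $v_ey_e$ and whose right endpoints are the numbers $u_ey_e$, each used once, such that $\operatorname{Dil}\sum_{V\in\mathcal V^0}\mathbf 1_V=1$.*

*Proof.* Start with $[-ac,-c]$, $[c',ac]$ and $[Rc,Rc']$. Their dilates tile the line, and they account for $e=1,3,4$.

For each $s$ write $y=y_{2s+3}$ and $y'=y_{2s+4}$.

* If $n_s\ge0$, then $y<y'$. Put $J_s=[y,y']$ and $J_s'=a^sJ_s$.
* If $n_s<0$, then $y'<y$. Put $J_s=a^s[y',y]$ and $J_s'=a^{-s}J_s$.

The length of $J_s$ does not depend on $K_s$ or $R$, and changing $K_s$ translates $J_s$ in steps of a fixed size. So for large $R$ we can choose the $K_s$ and $K$ so that the intervals $J_s$ and the point $aK$ are disjoint and lie in the interior of $[Rc,Rc']$.

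Cut $[Rc,Rc']$ at $aK$ and at the endpoints of the $J_s$. Then replace each piece $J_s$ by its dilate $J_s'$. The dilation sum is unchanged, and the table shows that the endpoints are as stated. ∎

Now thicken each $y_e$ to a short interval $I_e=[\alpha_e,\beta_e]$ with $\alpha_e<y_e<\beta_e$ and $0\notin I_e$. Put $F=\sum_e\mathbf 1_{I_e}$.

Shrink the members of $\mathcal V^0$ by replacing each left endpoint $v_ey_e$ by $v_e\beta_e$ and each right endpoint $u_ey_e$ by $u_e\alpha_e$. Call the resulting family $\mathcal V$. The removed pieces are dilates of the two parts of each $I_e$. Therefore
$$\operatorname{Dil}\Big(F+\sum_{V\in\mathcal V}\mathbf 1_V\Big)=1.\tag{11}$$

Put $H_e=[\beta_e-k_e,\ \alpha_{e+1}-k_{e+1}]$ for $e<E$, and $H_E=[\beta_E-k_E,\ \alpha_1+L]$. The intervals $I_e-k_e$ and $H_e$ tile $[\alpha_1,\alpha_1+L]$. Therefore
$$\operatorname{Per}\Big(F+\sum_e\mathbf 1_{H_e}\Big)=L.\tag{12}$$

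Let $\mathcal U$ consist of the intervals $U_e=v_eH_e$. By (10),
$$\sum_e|U_e|=L+\sum_e\big(u_e(\alpha_e-k_e)-v_e(\beta_e-k_e)\big)=\sum_e(u_e\alpha_e-v_e\beta_e)=\sum_{V\in\mathcal V}|V| .$$

Moving $\alpha_e$ by $\delta/u_e$ moves one right endpoint in $\mathcal U$ and one in $\mathcal V$, both by $\delta$. Moving $\beta_e$ by $\delta/v_e$ does the same for two left endpoints. This defines a pairing as in Lemma 9. Its small perturbations are exactly the small changes of the $\alpha_e$ and $\beta_e$, and these preserve (11) and (12).

### 6.4. Proof of Proposition 7

Choose $\varepsilon>0$ with $[K-2\varepsilon,K+2\varepsilon]\subset I_2$. For each $V\in\mathcal V$, let $V^0\in\mathcal V^0$ be the interval from which it was obtained. It contains $V$ in its interior.

For each pair $(e,V)$, use Lemma 8 to choose a sequence of $\varepsilon$-chains from $V^0/v_e$ whose shifts are dense modulo $1$. We can make the auxiliary intervals of all these countably many chains pairwise disjoint. To do so, choose the chains one at a time, each with its auxiliary intervals closer to $K$ than all earlier ones. Put
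$$\Sigma(U_e,V)=\{v_e(\sigma+m):\ \sigma\text{ is the shift of a chain chosen for }(e,V),\ m\in\mathbb Z\}.$$
This set is dense in $\mathbb R$.

Apply Lemma 9, with a perturbation so small that each $V$ stays in the interior of $V^0$ and $[K-\varepsilon,K+\varepsilon]$ stays in the interior of $I_2$. For each piece $J\subset V$ that is moved into $U_e$ by $v_e(\sigma+m)$, take the function $g_{J/v_e}$ of the corresponding chain. Let $f$ be the sum of $F$ and these finitely many functions.

The pieces $J$ tile the members of $\mathcal V$, and the intervals $J/v_e+\sigma+m$ tile the $H_e$. So (8), (11) and (12) give
$$\operatorname{Per}f=L,\qquad\operatorname{Dil}f=1 .$$

Pieces that use the same chain have disjoint interiors, and all auxiliary intervals are disjoint. So the negative terms of $f$ are supported on essentially disjoint subintervals of $I_2$, where $F\ge1$. Thus $f\ge0$ almost everywhere. Since $f$ is integer-valued and $\operatorname{Dil}f=1$, it is the indicator of a finite union $W$ of intervals bounded away from $0$.

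It remains to make the endpoints generic. Replace every $\alpha_e$, $\beta_e$ and $J$ by $\alpha_e+\eta/u_e$, $\beta_e+\eta/v_e$ and $J+\eta$. This translates all members of $\mathcal U$ and $\mathcal V$ by $\eta$. For small $\eta$ the construction therefore remains valid with the same chains.

Each of the finitely many endpoints occurring in $f$ now has the form $\text{const}+a^i\eta$. Since $\mathbb Q(a)$ is countable, we can choose $\eta$ so that none of them lies in $\mathbb Q(a)$. ∎

## 7. Proof of Theorem 1

**(1)⇒(4).** In dimension one, $\Delta_a=\mathbb Z[a,a^{-1}]$. By Theorem 2, $L=(a-1)Q(a)$ for some $Q\in\mathbb Z[x,x^{-1}]$. For large $N$, the expression $x^N\big(L-(x-1)Q(x)\big)$ is an integer polynomial. It vanishes at $a$ and equals $L\neq0$ at $1$. So $a$ is algebraic. By Gauss's lemma, $m_a$ divides this polynomial in $\mathbb Z[x]$. Evaluating at $1$ gives $m_a(1)\mid L$.

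**(4)⇒(2).** Combine Propositions 7 and 6.

**(2)⇒(3).** Take $\theta\in C_c^\infty$ equal to $1$ near $0$, with $\int\theta\ne0$. Choose $c_{l,R}$ so that $\psi_l\,\theta(\cdot/R)-c_{l,R}\theta$ has integral zero. As $R\to\infty$, these functions converge to $\psi_l$ in the Schwartz topology. Since their integrals vanish, they also converge in $\|\cdot\|_*$. By the bound in Lemma 4, they form a Riesz wavelet for large $R$.

**(3)⇒(1).** This was shown at the end of Section 2. ∎
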